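\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\title{Sharp density thresholds for word patterns\\ in the alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u_1,\dots,u_d$ be words in a free group, none a proper power and no two conjugate up to inversion. We show that for any sets $B_1,\dots,B_d\subseteq A_n$ of density at least $n^{-1/M}\log^{O(1)}n$, some substitution of even permutations puts every $u_j$ in $B_j$. Here $M<d$ is an explicit positive integer determined by the words. The hypothesis on the words is necessary, and the exponent is best possible whenever $M\ge2$ or one of the words lies in the group generated by the others. This gives the optimal exponent for all equations $x_0=w(x_1,\dots,x_k)$ with each variable confined to its own set, for progressions of every length, for Brauer configurations and for sets of finite products. The proof combines surgery on Schreier graphs, an entropy-driven packing process and an absorption argument based on Gowers norms along random commuting permutations.
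\end{abstract}

\section{Introduction}

How dense must a subset of $A_n$ be before it has to contain a solution of a given equation? For $x_0=x_1x_2$ this is the problem of product-free sets. Kedlaya \cite{Ke} constructed examples with density of order $n^{-1/2}$, Gowers \cite{Go} proved the upper bound $O(n^{-1/3})$, Eberhard \cite{Eb} showed that $1/2$ is the correct exponent, and Keevash, Lifshitz and Minzer \cite{KLM} identified the extremal sets. The last paper ends by asking what happens for other words. We study this question for arbitrary systems of words.

A \emph{pattern} is a tuple $u=(u_1,\dots,u_d)$, $d\ge2$, of elements of a finitely generated free group $\FF$. Sets $B_1,\dots,B_d\subseteq A_n$ \emph{contain} $u$ if some homomorphism $\phi\colon\FF\to A_n$ has $\phi(u_j)\in B_j$ for all $j$, and otherwise they \emph{avoid} it. The \emph{threshold} $\tau_n(u)$ is the largest value of $\min_j|B_j|/|A_n|$ over sets avoiding $u$.

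We call $u$ \emph{independent} if no $u_j$ is trivial or a proper power, and $u_i$ is not conjugate to $u_j^{\pm1}$ for $i\ne j$. For such $u$ we put
\[
M=M(u)=\max_{l}\ \max_{g\notin\ip{u_l}}\ \bigl|\{j:\ \ip{u_j}\cap\ip{u_l}g\ne\varnothing\}\bigr|,
\]
so that $1\le M\le d-1$. If we think of the cosets of the groups $\ip{u_j}$ as lines, then $M$ is the largest number of lines through a point that meet one line not through it.

\begin{thm}\label{thm:main}
For every independent pattern $u$ there is $C$ such that, for all large $n$,
\[
\tau_n(u)\le n^{-1/M}\log^Cn .
\]
\end{thm}

\subsection{Sharpness}

Neither the hypothesis nor the exponent can be improved.

\begin{thm}\label{thm:lower}
If $u$ is not independent then $\tau_n(u)=\Omega(1)$. If $u$ is independent, and either $M\ge2$ or some $u_j$ lies in the subgroup generated by the other words, then $\tau_n(u)=\Omega(n^{-1/M})$.
\end{thm}

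Thus a pattern is contained in all sets of positive density, for large $n$, exactly when it is independent. In that case a polynomially small density already suffices.

\subsection{Equations}

The equation $x_0=w(x_1,\dots,x_k)$ corresponds to the pattern $(x_1,\dots,x_k,w)$. It is independent unless $w$ is trivial, a proper power or conjugate to some $x_i^{\pm1}$. Among independent equations there are only two kinds of behaviour.

\begin{cor}\label{cor:eq}
Suppose that $(x_1,\dots,x_k,w)$ is independent. Up to a factor $\log^{O(1)}n$, its threshold is $n^{-1/2}$ if $w=x_i^ax_j^b$ for some $i,j,a,b$, and $n^{-1}$ otherwise.
\end{cor}

In particular, these are upper bounds for the density of a single set with no solution, the quantity asked about in \cite{KLM}. For $w=x_1x_2$ we recover Eberhard's exponent, though not the exact result of \cite{KLM}.

\subsection{Progressions and finite products}

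\begin{cor}\label{cor:ex}
Up to a factor $\log^{O(1)}n$, the threshold is
\begin{enumerate}
\item $n^{-1}$ for the progression $(x,yx,\dots,y^{k-1}x)$, for every $k\ge3$;
\item $n^{-1/k}$ for the Brauer configuration $(y,x,yx,\dots,y^{k-1}x)$, for every $k\ge2$;
\item $n^{-1/2}$ for the pattern of all products $x_{i_1}\cdots x_{i_s}$ with $1\le i_1<\dots<i_s\le k$, for every $k\ge2$.
\end{enumerate}
In (2) and (3) the lower bound is attained with all the sets equal.
\end{cor}

For comparison, three-term progressions were shown to mix by Tao \cite{Tao} in special linear groups, by Peluse \cite{Pe} in finite simple groups and by Bhangale, Harsha and Roy \cite{BHR} in all quasirandom groups. Bergelson and Tao \cite{BT} studied a four-term pattern, and Keevash and Lifshitz \cite{KL} treated the equation $x_0x_2=x_1^2$ inside a single subset of $S_n$. For (3), Gowers \cite{Go} proved a bound whose exponent tends to zero exponentially in $k$. The mixing results count solutions, whereas we prove only that they exist. We know of no earlier result for general words, even at positive density.

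\subsection{Techniques}

\subsubsection*{Labelling an action}
The spectral method of \cite{Go,Eb,KLM} uses the fact that the number of products is a matrix coefficient of a convolution operator. A general pattern has no such description. We instead build an action of $\FF$ on an unlabelled $n$-set in which every $u_j$ has a suitable cycle type, and then look for a labelling by $[n]$. The word $u_j$ reads the labels in the order in which they lie along its cycles. We call this its \emph{view}, and we need each of the $d$ views to lie in a prescribed set.

\subsubsection*{Packing and absorption}
Most of the action consists of copies of a box of polylogarithmic size. We label these one at a time, so that each view evolves almost as if it were sampled from its own target set. This is where $M$ appears. If $M$ words each require a certain neighbour of some label to lie in a set of density $\alpha$, then they jointly steer one line into an event of probability $\alpha^M$. A dense set can forbid such an event only if $\alpha^M$ is at most about $1/n$. As in \cite{Eb}, the basic tool is the inequality of Carlen, Lieb and Loss \cite{CLL}.

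Packing gives only an approximate solution. To finish, we reserve part of the action in advance, in the spirit of the absorbing method \cite{RRS}. The constraints left on this part have no strong local structure, and we show that such constraints are nearly independent. The key estimate concerns Gowers norms along random commuting permutations, and reduces to a three-term progression in an affine group.

\subsection{Organisation of the paper}

Section \ref{sec:obs} proves Theorem \ref{thm:lower} and deduces the corollaries. Section \ref{sec:info} collects inequalities on the symmetric group, and Section \ref{sec:surg} constructs the actions. Packing and absorption are treated abstractly in Sections \ref{sec:pack} and \ref{sec:abs}, and are combined in Section \ref{sec:proof} to prove Theorem \ref{thm:main}. We close with two open problems.

\section{Obstructions}\label{sec:obs}

Our examples generalise the product-free sets of Kedlaya and Crane (see \cite{KLM}).

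\begin{proof}[Proof of Theorem \ref{thm:lower}]
Any set that we do not specify is $A_n$. If $u_j$ is a $p$th power with $p$ prime, then the number of $p$-cycles of $\phi(u_j)$ is divisible by $p$, so we let $B_j$ consist of the permutations with exactly one $p$-cycle. If $u_i$ is conjugate to $u_j^{\pm1}$, we let $B_i$ be the derangements and $B_j$ their complement. If $u_j$ lies in the group generated by the other words, we let the other sets be the stabiliser of $1$ and $B_j$ its complement.

Now let $M\ge2$. There are $l$, $g$ and an $M$-set $J\not\ni l$ with $u_j^{a_j}=u_l^{b_j}g$ for $j\in J$. The $a_j$ are nonzero, and the $b_j$ are distinct by independence. Fix $I\subseteq[n]\setminus\{1\}$ of size $\lfloor n^{1-1/M}/2\rfloor$ and put
\[
B_j=\{\pi:\pi^{a_j}(1)\in I\}\quad(j\in J),\qquad
B_l=\{\pi:\text{no $q$ has $\pi^{b_j}(q)\in I$ for all $j\in J$}\}.
\]
For $j\in J$ the set $B_j$ has density $\sim|I|/n$. The expected number of offending $q$ for a random $\pi$ is at most $2^{-M}+o(1)$, so $B_l$ has density at least $1/2$. Taking $q=\phi(g)(1)$ shows that these sets avoid $u$.
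\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:eq} and \ref{cor:ex}]
In each pattern one word lies in the group generated by the others, so it is enough to compute $M$. Two indices $i,j$ counted in its definition give a relation $u_i^a=u_l^bu_j^c$ with $i,j,l$ distinct and $abc\ne0$.

For an equation, such a relation must involve $w$, and it forces $w$ to be a product of nonzero powers of the two generators involved. As $w$ determines these generators, $M\le2$, with equality exactly in the stated case.

The words in Corollary \ref{cor:ex} have pairwise non-proportional primitive images in the abelianisation, so the patterns are independent. In (1), after substituting $y^{-i}x$ for $x$ with a suitable $i$ and comparing exponent sums, a relation would equate $(y^sx)^{a+c}$ with $x^a(y^tx)^c$ or $(y^tx)^cx^a$, where $0<s<t$ and $a,c>0$. These positive words begin differently, so $M=1$. In (2) the coset $\ip yx$ shows that $M=k$. In (3) we have $M=2$, as a two-dimensional subspace contains at most three nonzero $0/1$ vectors.

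For (2), the construction above has all $a_j=1$. Conditioning on $\pi(1)\in I$ leaves the expected number of offending $q$ at most $2^{-k}+o(1)$, so the intersection of the sets has density $\Omega(n^{-1/k})$. The case $k=2$ also serves for (3).
\end{proof}

\section{Information on the symmetric group}\label{sec:info}

Here we state the results that we quote, and show that a periodic partition with random phases says almost nothing about a dense set.

\subsection{Notation}

From now on $u$ is a fixed independent pattern, constants may depend on $u$, and $n$ is large. We write $L=\log n$, and call a quantity \emph{tiny} if it is $n^{-\omega(1)}$. We ignore inessential rounding. The parameter $z\ge L^{10}$ is a fixed power of $L$, and $\Lambda\ge1$ satisfies
\begin{equation}\label{eq:Lambda}
\Lambda^M\le n/z^{C_1},
\end{equation}
where the constant $C_1$ is much larger than every other exponent of $z$ below.

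For a group $H$, we write $\Pi_H$ for the projection onto $H$-invariants. We put $\Ent f=\E f\log f-\E f\log\E f$. Given a probability density $F$ with respect to a uniform measure, the \emph{information} in a random variable $\mathcal X$ is $I(\mathcal X)=\Ent\E[F\mid\mathcal X]$. If the definition of $\mathcal X$ involves auxiliary random choices, we regard them as known and average $I$ over them.

We use Pinsker's inequality in the following form. Suppose that $\mathcal X$ determines $\mathcal S$ and $I(\mathcal X)-I(\mathcal S)=o(1)$. If we sample $\mathcal S$ from $F$, and then $\mathcal X$ from the uniform measure conditioned on $\mathcal S$, we obtain the law of $\mathcal X$ under $F$ up to $o(1)$ in total variation.

\subsection{Entropy and characters}

\begin{lem}\label{lem:BL}
\begin{enumerate}
\item Let $\kappa$ be a uniformly random permutation, and $S$ a random subset of its domain containing each point with probability at most $p$. Then $\E_S\Ent\E[f\mid\kappa|_S]\le2p\Ent f$ for all $f\ge0$.
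\item Let $y^1,\dots,y^h$ be the first $h$ rows of an array whose columns are independent uniformly random permutations. Then $\E\prod_ag_a(y^a)\le\prod_a\|g_a\|_2$, and $\sum_a\Ent\E[f\mid y^a]\le2\Ent f$.
\end{enumerate}
Both entropy inequalities also hold with $\Var$ in place of $\Ent$.
\end{lem}

Part (1) is \cite[Proposition 20]{BCLM}, in the equivalent entropy form given by \cite{CC}. Part (2) for one column is due to \cite{CLL}, and the product inequality extends to several columns by induction. The variance forms follow by linearising at $f=1$.

An irreducible representation of $\Alt(k)$ arising from a partition $\lambda$ has \emph{level} $\ell=k-\max(\lambda_1,\lambda_1')$. It occurs in the permutation representation on injective $\ell$-tuples, but not in that on $(\ell-1)$-tuples. For large $k$ its dimension is at least $k-1$ if $\ell\ge1$, and is $k^{\omega(1)}$ if $\ell\to\infty$. Averaging over an even conjugacy class of $S_k$ acts on it as the scalar $\chi_\lambda(\sigma)/\chi_\lambda(1)$. By Frobenius' formula, this scalar satisfies
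\begin{equation}\label{eq:3cyc}
1-6\ell/k\le\chi_\lambda(\sigma)/\chi_\lambda(1)\le(1-\ell/k)^2+O(1/k)\qquad\text{if $\sigma$ is a $3$-cycle.}
\end{equation}
Larsen and Shalev \cite[Theorem 1.3]{LS} proved that for fixed $c\in(0,1]$ and large $k$,
\begin{equation}\label{eq:LS}
|\chi_\lambda(\sigma)|\le\chi_\lambda(1)^{1-c/3}\qquad\text{if $\sigma$ has at most $k^{1-c}$ fixed points.}
\end{equation}

\subsection{Random phases}

Let $U$ be a set of size $k\in[n/z,n]$, partitioned into \emph{windows} of size at most $z$. Suppose that each point has a residue in $\Z_P$, and that all residues occur equally often in each window. Shift the residues in each window by an independent uniform \emph{phase}. The shifted residues divide $U$ into $P$ \emph{classes}. Let $H$ be the product of the alternating groups on the classes.

\begin{lem}\label{lem:phase}
Let $F\le\Lambda$ be a density on an $\Alt(U)$-invariant set of bijections $\kappa$ whose domain contains $U$. Then $I(\kappa H)-I(\kappa\Alt(U))=o(1)$.
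\end{lem}

\begin{proof}
On each coset of $\Alt(U)$ we have $\Ent g\le\Var g/\E g$ for $g\ge0$, and $\E F^2\le\Lambda\E F$. So it suffices to show that $\E\Pi_H$ has norm at most $z^{O(1)}/n$ in each irreducible representation of level $\ell\ge1$.

Suppose first that $\ell\le k/z^3$. Realise the representation by functions $f$ on injective $\ell$-tuples, extended by zero to $U^\ell$. These sum to zero in each coordinate. The $H$-orbit of a tuple is determined by the classes of its entries, and has size at least $(k/2P)^\ell$. Hence
\[
\ip{f,\Pi_Hf}\le2^\ell\ip{f,E^{\otimes\ell}f},
\]
where $E$ projects $\mathbb C^U$ onto the span of the unit vectors $v_\chi=k^{-1/2}\chi(\text{class})$, for the nontrivial characters $\chi$ of $\Z_P$.

The matrix $\E E$ is block diagonal with respect to the windows, so its norm is at most $z^2/k$. This deals with $\ell=1$. For an independent copy $E'$ we have $\operatorname{tr}EE'=\sum_\chi|\ip{v_\chi,v_\chi'}|^2$, and each inner product is a sum of independent centred terms, one for each window. Khintchine's inequality gives
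\[
\|\E E^{\otimes\ell}\|_{\mathrm{HS}}^2=\E(\operatorname{tr}EE')^\ell\le(O(z^2\ell/k))^\ell,
\]
which suffices for $2\le\ell\le k/z^3$.

If $\ell>k/z^3$, take $s=z^6$ independent uniform $3$-cycles $\sigma_a$. Except with probability $z^{O(1)}/n$, their $3s$ points lie in different windows. Then they commute, and lie in $H$ independently with probability $P^{-2}$, so the average of $\Pi_H$ over the phases is at most $\prod_a\bigl(1-P^{-2}(1-\Pi_{\ip{\sigma_a}})\bigr)$. By \eqref{eq:3cyc}, the expectation of this product is a scalar at most $(1-\Omega(z^{-5}))^s$, which is tiny.
\end{proof}

\section{Surgery on partial actions}\label{sec:surg}

In this section we show that a partial action with small boundary can be completed so that the cycles of all $d$ words pass through it in any prescribed manner. Joining coset diagrams to control cycle structure goes back to Higman and Conder \cite{Co}, and our use of commutators resembles Barrington's \cite{Ba}.

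\subsection{Tracks, clamps and switches}

Write $u_j=s_jw_js_j^{-1}$ with $w_j$ cyclically reduced. A \emph{partial action} $G$ is a finite set with a partial injection for each generator, viewed as a labelled graph. A \emph{stub} is a missing half-edge, and $b(G)$ is the number of stubs.

A \emph{$j$-track} is a maximal path spelling out part of the periodic word $w_j^\infty$, with the places between consecutive copies of $w_j$ marked. The vertices at these places are its \emph{stations}. Every vertex is a station of exactly one $j$-track. Closed tracks correspond to cycles of $w_j$, and there are $O(b(G))$ other tracks.

Two periodic words that agree for longer than the sum of their periods coincide, and no $w_j$ is conjugate to its inverse. So independence gives a constant $K_0$ such that \emph{two different tracks, or two passages of one track, run together for at most $K_0$ edges, in either direction}.

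Consequently, after hanging full trees of depth $K_0+1$ on the stubs, the continuations of the old tracks end at different stubs. We can then \emph{wire} the end of one $j$-track to the start of another, by a new path with any sufficiently large number of stations. No other track runs the length of this path.

Let $\tau$ be a non-closed $j$-track that crosses an edge $e$, and later an edge $e'$, at the same letter of $w_j$. Suppose that $e$ and $e'$ are the middle edges of two disjoint long paths of vertices of degree two. Every other track through $e$ stays within the first path, and has a twin through $e'$. Wire its end beyond $e$ to the end of its twin before $e'$, where `beyond' and `before' refer to the direction of $\tau$. We call the result a \emph{clamp} on $\tau$, with \emph{gates} $e$ and $e'$.

Suppose that a partial action contains $N$ disjoint copies of a clamp, and let $g\in\Alt(N)$. To \emph{twist} by $g$, reconnect the copies of $e$ so that they lead from copy $a$ to copy $g(a)$ in the direction of $\tau$, and reconnect the copies of $e'$ by $g^{-1}$. Every track through the clamp now moves from copy $a$ to copy $g(a)$ at its first gate, and moves back at its second. Thus the twist conjugates each $w_i$ by the permutation that applies $g$ to the copies of the stations lying between the gates on $i$-tracks.

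A \emph{$j$-switch} is a long $j$-track, its \emph{spine}, carrying two clamps whose gates alternate along it. If we twist $N$ copies of a switch, the ends of the spines are permuted by the commutator of the two twists, while every other track ends in the copy where it began. For $N\ge5$ every element of $\Alt(N)$ is a commutator in $\Alt(N)$ \cite{Ore}, so we can realise any even permutation of the spines.

\subsection{Completing a partial action}

\begin{lem}\label{lem:complete}
There is a constant $K$ with the following property. Let $\pi_j$ be an even permutation of an $n$-set $V_j$, for each $j$. Let $G$ be a partial action on a subset of an $n$-set $V$, with $|G|+K(b(G)+1)\le n$. Let $\iota_j\colon G\to V_j$ be injections such that
\begin{enumerate}
\item the image of $\iota_j$ meets every cycle of $\pi_j$;
\item if $w_jv$ is defined then $\iota_j(w_jv)=\pi_j\iota_j(v)$;
\item if $w_jv$ is undefined then the $K$ points following $\iota_j(v)$ in its cycle are outside the image.
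\end{enumerate}
Then $G$ extends to $\phi\colon\FF\to\Alt(V)$, and each $\iota_j$ extends to a bijection $V\to V_j$ of prescribed parity, with $\iota_j\phi(w_j)=\pi_j\iota_j$.
\end{lem}

\begin{proof}
\emph{A building block.} A \emph{shielded edge} is an edge all of whose tracks are wired, at both ends, to the spines of fresh switches. Let $Z_0$ be the disjoint union of one shielded edge for each generator and, for each $j$, two pairs of $j$-switches. The spines in these pairs are wired so that they start $a$ and $a+1$ stations apart respectively, for a constant $a$.

Hang trees of depth $K_0+1$ on $Z_0$ and pair up the stubs by new edges to obtain an action. Since $Z_0$ has no closed track, every track uses a new edge. No track enters and next leaves by the same new half-edge, since it would run together with itself along a branch of a tree. So each track spells a nontrivial element of the free group on the new edges. By residual finiteness there are covers with $m\to\infty$ sheets, containing $m$ copies of $Z_0$, that have only $o(m)$ tracks.

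If a track in such a cover contains no spine, pick one of its edges outside the copies of $Z_0$. Exchange its head with that of an unused shielded edge with the same label. All tracks through the two resulting edges contain spines, and no other track changes. After $o(m)$ steps we have a finite action $Z$ in which every track contains a spine, and in which at least two shielded edges with each label remain unused. We fix $Z$.

\emph{A first completion.} Pair up the stubs of $G$. For each pair, delete a shielded edge from a fresh copy of $Z$ and attach the pair in its place. The same operation applied to a single vertex gives an action of size $1$ modulo $|Z|$. By adding such actions and at least one further copy of $Z$ we reach exactly $n$ vertices. In that further copy we exchange the heads of two shielded edges where necessary, to make every generator even.

\emph{Reordering.} Fix $j$, and cut the cycles of $w_j$ at the start of the spine of each $j$-switch. Apart from the closed tracks of $G$, this divides the stations into \emph{atoms}. Each atom contains the stations of at most one track of $G$, and at most $K'$ other stations, where $K'$ depends only on $Z$. The map $\iota_j$ dictates the positions of the atoms that meet $G$. These leave $O(b(G))$ gaps in $V_j$, each of length at least $K-2K'$, whose total length equals that of the other atoms.

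Every copy of $Z$ contains atoms of lengths $a$ and $a+1$. As $K$ is large, we can reserve $a^2+K'$ of each for every gap. Fill each gap but the last with unreserved atoms until between $a^2$ and $a^2+K'$ places remain, then finish it from its reserve and release the rest of that reserve. The reserves are much shorter than the gaps, so unreserved atoms do not run out. The last gap takes all remaining atoms.

The new successor map on atoms differs from the old one by an even permutation, since both $w_j$ and $\pi_j$ are even. We realise it by twisting the $j$-switches. Beyond this reordering, the twists only conjugate the $w_i$ by even permutations supported outside $G$, so we can treat each $j$ in turn. Finally, exchanging the positions of two atoms of the same odd length changes the parity of $\iota_j$ alone.
\end{proof}

\subsection{Boxes}

Let $\widehat Q$ denote the action obtained from a partial action $Q$ by hanging infinite trees on its stubs.

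\begin{lem}\label{lem:box}
For every large $D$ there is a partial action $Q$ with $D\le|Q|\le D^{13}$ and $b(Q)=O(|Q|/\sqrt D)$, whose tracks are non-closed and have at most $D/2$ stations. Moreover, no nontrivial element $u_i^au_j^bu_l^c$ with $|a|,|b|,|c|\le D$ fixes a point of $\widehat Q$.
\end{lem}

\begin{proof}
Embed $\FF$ in $\mathrm{SL}_2(\Z)$. For each of these $O(D^3)$ elements $g$ choose a nonzero entry of $g-1$. The product of the chosen entries has absolute value $e^{O(D^4)}$, so some prime $p=O(D^4)$ does not divide it. Take the Cayley graph of the image of $\FF$ modulo $p$, and delete each edge independently with probability $D^{-1/2}$. Any $D/2$ consecutive steps of a track use at least $D/2$ different edges, so a union bound shows that the remaining graph $Q$ has the first properties with positive probability. The last property holds as $\widehat Q$ maps equivariantly to the Cayley graph.
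\end{proof}

\section{Packing}\label{sec:pack}

We now show how to label many copies of a box so that all $d$ views look typical.

\subsection{The packing proposition}

A \emph{line system} is a set $Y$ with $d$ partitions, whose parts are called \emph{$j$-lines} for $j\in[d]$. We require that two lines in different directions share at most one point, and that at most $M$ lines through a point $v$ meet any given line not through $v$. We add to each line a private point, whose value will specify a `slot', and we assume that there are then at most $z$ points.

Each point $v$ has a set $X_v$ of $N$ values, and a \emph{box} is an element $y\in\prod_vX_v$. A \emph{packing} of length $t$ is a sequence of $t$ boxes that repeats no value in any coordinate. It is \emph{full} if $t=N$. A function of packings is \emph{$j$-symmetric} if it depends only on the unordered sets $\{y^1|_\lambda,\dots,y^t|_\lambda\}$, for the $j$-lines $\lambda$.

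\begin{prop}\label{prop:pack}
Let $n/z\le m\le N/2\le n/2$, and let $t$ be uniform in $(N-2m,N-m]$. For each $j$, let $F_j\le\Lambda/z$ be a $j$-symmetric density on full packings, and let $\Psi_{j,t}$ be $j$-symmetric $[0,1]$-valued functions of packings of length $t$. Then for some $t$ there is a packing of length $t$ with
\[
\sum_j\Psi_{j,t}\le\sum_j\E_t\,\E[F_j\Psi_{j,t}]+o(1).
\]
\end{prop}

We may replace $F_j$ by $(1-1/L)F_j+1/L$. We choose the boxes in turn. Let $\Gamma_j$ be the conditional expectation of $\E_t\Psi_{j,t}$ under $F_j$, given the boxes chosen so far. Call a quantity \emph{negligible} if it is $O(1/(nz))$. It suffices to show that after any $s<N-m$ steps, some next box increases $\sum_j\Gamma_j$ by at most a negligible amount.

Let $y$ be a uniformly random next box; its coordinates are independent. Let $R^j(y)$ be its conditional density under $F_j$, and $\tilde R^j(y)$ its conditional density under the measure proportional to $F_j(1+\E_t\Psi_{j,t})$. Both lie in $[n^{-2},\Lambda]$. Choosing $y$ increases $\Gamma_j$ by $(1+\Gamma_j)\psi^j(y)$, where
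\[
\psi^j=\tilde R^j/R^j-1\in[-1,1].
\]
So Proposition \ref{prop:pack} follows once we find $B(y)\ge0$ with $\E B\ge1/2$ such that $\E B\psi^j$ is negligible for every $j$.

\subsection{The one-step densities}

Put $\eta=z^2/n$ and $\theta_i=z^{-10^i}$ for $1\le i\le4$. By \eqref{eq:Lambda}, quantities of the form $z^{O(1)}\Lambda^M\eta^2$ and $z^{O(1)}\Lambda^{1/2}\eta^{3/2}$ are negligible.

Let $R$ be $R^j$ or $\tilde R^j$. For a set $J$ of $j$-lines put $R_J=\E[R\mid y_J]$, and write
\[
R=1+\sum_\mu r_\mu+\rho,\qquad r_\mu=R_\mu-1,
\]
where $\mu$ runs over the $j$-lines. We will often use the fact that
\begin{equation}\label{eq:ent}
\E\min\bigl(|g-1|,|g-1|^2\bigr)=O(\Ent g)\qquad\text{for every density $g$.}
\end{equation}

\begin{lem}\label{lem:step}
\begin{enumerate}
\item For disjoint $J,J'$ and every value of $y_J$, the density $R_{J\cup J'}/R_J$ has entropy at most $\eta$.
\item $\|\rho\|_2\le\Lambda^{1/2}\eta$.
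\item The probability that $|R-1|>\theta_2$ while all $|r_\mu|\le\theta_2/4z$ is at most $z^{O(1)}\eta^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We can write $R=\E_tR^{(t)}$ with $R^{(t)}=\E[f_t\mid y]\in[R/4,4R]$. Here $f_t\le\Lambda$ is a nonnegative $j$-symmetric function of the next $h_t$ boxes, where $h_t=t-s$ if $t>s$, and $h_t=N-s$ otherwise. Note that $\E_t(1/h_t)=O(L/m)$.

For (1), condition on $y_J$. By symmetry and Lemma \ref{lem:BL}(2), $\Ent R^{(t)}_{J\cup J'}=O(LR_J/h_t)$. Now use the convexity of $\Ent$.

For (2), consider centred symmetric functions of the next $h_t$ values of a single line. Conditioning on the first value multiplies their squared norm by at most $\min(1,2/h_t)$, by Lemma \ref{lem:BL}(2). Different $j$-lines are independent, so these factors multiply on the components of the Efron--Stein decomposition over the lines. Hence $\|\rho\|_2\le\E_t(2/h_t)\|f_t\|_2\le\Lambda^{1/2}\eta$.

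For (3), reveal the lines in a fixed order, and stop at the first $i$ for which the conditional expectation of $R$ given $i$ lines differs from $1$ by more than $i\theta_2/z$. This shows that it is enough to bound, for a set $J$ and a line $\mu\notin J$, the probability $p$ of the event
\[
\mathcal B=\{R_J,R_\mu\in[1/2,2],\ |\Delta R|\ge\theta\},\qquad\theta=\theta_2/2z,
\]
where $\Delta g=g_{J\cup\mu}-g_J-g_\mu+\E g$. By (1) and \eqref{eq:ent}, the probability of $\mathcal B$ given any value of $y_J$, or any value of $y_\mu$, is at most $z^{O(1)}/n$. Put $\varphi=\Delta(1_{\mathcal B}\operatorname{sign}\Delta R)$. Then $|\varphi|\le4$, the function $\varphi$ is centred in each of its two variables, and
\[
\E R\varphi=\E1_{\mathcal B}|\Delta R|\ge\theta p.
\]
On $\mathcal B$ we have $|\Delta R^{(t)}|=O(|\Delta R|/\theta)$, so the $t$ with $h_t<\theta^2m$ contribute at most half of $\E R\varphi$. Thus some $t$ with $h=h_t\ge\theta^2m$ has $\E f_t\varphi\ge\theta p/2$. By symmetry,
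\[
\E f_tW\ge h^2\theta p/2,\qquad\text{where}\quad W=\sum_{a,b\le h}\varphi(y^a_J,y^b_\mu)
\]
and $y^1,\dots,y^h$ are the next $h$ boxes.

Lemma \ref{lem:BL}(2), applied to exponentials, gives Bernstein's inequality for such sums: under the uniform measure, $|\sum_a(g(y^a)-\E g)|=O(z\sqrt h\|g\|_2+z^2\|g\|_\infty)$ except with probability $2e^{-z^2}$. As $y_\mu$ has at most $n^z$ values, except with tiny probability we have
\[
\max_{y_\mu}\sum_a|\varphi(y_J^a,y_\mu)|\le z^{O(1)}\qquad\text{and}\qquad\E_{y_\mu}\sum_a|\varphi(y^a_J,y_\mu)|\le z^{O(1)}(hp+1/n).
\]
A further application, to the centred function $g=\sum_a\varphi(y^a_J,\cdot)$, gives $|W|\le z^{O(1)}(h\sqrt p+1)$ except with tiny probability. Since $f_t\le\Lambda$ and $\E f_t\le4$, we deduce $h^2p\le z^{O(1)}(h\sqrt p+1)$, and so $p\le z^{O(1)}/h^2$.
\end{proof}

\subsection{Choosing the next box}

For a line $\lambda$ in direction $i$, we now let $R_\lambda$ and $r_\lambda$ refer to $R^i$, and $\tilde r_\lambda$ to $\tilde R^i$. Put $S_\lambda=|r_\lambda|+|\tilde r_\lambda|$. Under $F_i$ each unused value at $v$ occurs once, at a uniformly random future time. Hence
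\begin{equation}\label{eq:bal}
\E[r_\lambda\mid y_v]=0\qquad\text{for every point $v$.}
\end{equation}

Say that $y_v$ is \emph{heavy} if $\E[S_\lambda\mid y_v]>\theta_3$ for some $\lambda\ni v$. Let $H_v$ be the indicator of this event, and $H_0$ the indicator that no coordinate is heavy. By Lemma \ref{lem:step}(1), \eqref{eq:ent} and Jensen's inequality,
\begin{equation}\label{eq:heavy}
\E H_v(1+S_\lambda)=O(\eta/\theta_3^2),\qquad\E[H_0S_\mu\mid y_\lambda]\le\theta_3\quad(\mu\ne\lambda).
\end{equation}
The second bound uses the fact that $\lambda$ and $\mu$ share at most one point. We take
\[
B=H_0\Bigl(1+\sum_\lambda r_\lambda\Bigr)^++\sum_vH_v\prod_{\lambda\ni v}R_\lambda .
\]
Clearly $\E B\ge1-o(1)$. Fix $j$, write $R=R^j$ and $\psi=\psi^j$, and put $D=R\psi=\tilde R-R=\sum_\mu D_\mu+(\tilde\rho-\rho)$, where $D_\mu=\tilde r_\mu-r_\mu$ and $\mu$ runs over the $j$-lines. Let $\mu(v)$ be the $j$-line through $v$. If there is none, we read $D_{\mu(v)}=0$ and $R_{\mu(v)}=\tilde R_{\mu(v)}=1$. We write $\approx$ for equality up to a negligible error.

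\subsubsection*{The heavy terms}
Consider the measure $H_v\prod_{\lambda\ni v}R_\lambda$, which has mass $\E H_v$ by \eqref{eq:bal}. Reveal the $j$-lines in turn, starting with $\mu(v)$. Say that a later line $\mu$ \emph{fails} if it changes the conditional expectation of $R$ or $\tilde R$ by a factor outside $1\pm\theta_4/2z$.

At most $M$ lines through $v$ meet $\mu$. If we bound their factors $R_\lambda$ by $\Lambda$, the remaining measure has mass $\E H_v$ and makes $y_\mu$ uniform and independent of everything else. By Lemma \ref{lem:step}(1), failure therefore has measure at most $z^{O(1)}\Lambda^M\eta^2$. If no line fails then $\psi=D_{\mu(v)}/R_{\mu(v)}+O(\theta_4)$. As $z\theta_4\eta/\theta_3^2$ is negligible, \eqref{eq:bal} gives
\[
\sum_v\E H_v\psi\prod_{\lambda\ni v}R_\lambda\approx\sum_v\E H_vD_{\mu(v)}=\sum_v\E H_vD\approx\E(1-H_0)D=-\E H_0R\psi .
\]
For the second approximation we used $|D|\le\Lambda$ and the independence of the $H_v$. It remains to show that
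\begin{equation}\label{eq:light}
\E H_0\Bigl[\Bigl(1+\sum_\lambda r_\lambda\Bigr)^+-R\Bigr]\psi\approx0 .
\end{equation}

\subsubsection*{The light terms}
If $1+\sum r_\lambda<0$, then some $r_\lambda\le-1/z$, and the negative part is at most $\sum_{\lambda'\ne\lambda}S_{\lambda'}$. By \eqref{eq:heavy}, dropping the positive part in \eqref{eq:light} thus costs $O(z^4\eta\theta_3)$. By \eqref{eq:ent}, both $\E\psi^2$ and $\E|R-1||\psi|$ are $O(\eta)$. In particular $\E|\rho\psi|$ is negligible. So we need only treat $\E H_0r_\lambda\psi$ for lines $\lambda$ in directions other than $j$. All the errors below remain negligible after summing over lines. We first show that
\begin{equation}\label{eq:lin}
\E H_0r_\lambda\psi\approx\sum_\mu\E H_0r_\lambda D_\mu .
\end{equation}

On the event $S_\lambda\le\theta_1$, use $\psi-\sum_\mu D_\mu=\tilde\rho-\rho-(R-1)\psi$. By Cauchy--Schwarz and \eqref{eq:ent}, the error is $O(\Lambda^{1/2}\eta^{3/2}+\theta_1\eta)$.

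On the event $S_\lambda>\theta_1$, the measure $H_0|r_\lambda|$ has mass $O(\eta/\theta_1)$, and by \eqref{eq:heavy} the integral of each $S_\mu$ against it is $O(\theta_3\eta/\theta_1)$. This disposes of the terms $D_\mu$, and of the event that some $S_\mu>\theta_2/4z$. The events in Lemma \ref{lem:step}(3) have measure at most $z^{O(1)}\Lambda\eta^2$. Outside all these events $|\psi|=O(\theta_2)$, which contributes $O(\theta_2\eta/\theta_1)$. This proves \eqref{eq:lin}.

Finally, condition on the common coordinate of $\lambda$ and $\mu$, if there is one. Let $e$ be the conditional mean of $r_\lambda$ times the indicator that no coordinate on $\lambda$ is heavy, and define $e'$ in the same way from $D_\mu$. Then $|\E H_0r_\lambda D_\mu|\le\|e\|_2\|e'\|_2$. By \eqref{eq:bal}, $|e|$ is at most the conditional integral of $|r_\lambda|$ over the event that another coordinate on $\lambda$ is heavy. So \eqref{eq:heavy} gives $\|e\|_\infty\le z^{O(1)}\Lambda\eta$ and $\|e\|_1\le z^{O(1)}\eta$. Also $|e'|$ is at most both $\theta_3$ and the conditional mean of $S_\mu$, so $\|e'\|_2^2=O(\eta)$ by \eqref{eq:ent} and Jensen's inequality. Hence $\|e\|_2\|e'\|_2\le z^{O(1)}\Lambda^{1/2}\eta^{3/2}$. This proves \eqref{eq:light}, and with it Proposition \ref{prop:pack}. \qed

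\section{Absorption}\label{sec:abs}

The aim of this section is to show that twisting clamps at random makes the views nearly independent, provided that the functions tested have no strong local structure.

\subsection{Gowers norms along commuting permutations}

Let $p$ be a large prime, let $p'\equiv1\pmod p$ be a prime, and let $W$ be a set whose size is divisible by $p^mp'$. A \emph{free $m$-tuple} is a tuple $(h_1,\dots,h_m)$ in $\Alt(W)$ that defines a free action of $\Z_p^m$. All such tuples are conjugate under $\Alt(W)$, since exchanging two orbits is an odd permutation that centralises the tuple.

On $\Alt(W)^k$, let $T_\epsilon$ be the noise operator that keeps each coordinate with probability $\epsilon$ and otherwise resamples it. For $\omega\in\{0,1\}^m$ write $h^\omega=\prod_ih_i^{\omega_i}$.

\begin{lem}\label{lem:cube}
For each $m\ge1$ there is $c>0$ such that the following holds with $\epsilon=p^{-c}$. Let $x\in\Alt(W)^k$ be uniform, and let $h$ consist of an independent uniformly random free $m$-tuple in each coordinate. Then for all $f_\omega\colon\Alt(W)^k\to[-1,1]$,
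\[
\Bigl|\E\prod_{\omega}f_\omega(xh^\omega)\Bigr|\le\ip{f_0,T_\epsilon f_0}^c .
\]
\end{lem}

\begin{proof}
For $m=1$ this follows from Cauchy--Schwarz and \eqref{eq:LS}.

Let $m=2$. By the symmetry of the cube, it is enough to give a bound in terms of $f=f_{10}$. Let $A=\mathbb F_{p'}\rtimes\mu_p$, where $\mu_p\le\mathbb F_{p'}^*$ has order $p$ and $(a,s)(b,\zeta)=(a+sb,s\zeta)$. In each coordinate choose a uniformly random free action of $A\times\ip t$ on $W$, where $t$ has order $p$, and a uniform $g=(b,\zeta)\in A$ with $\zeta\ne1$. Then $(g,g^{-1}t)$ is a uniformly random free pair. So our average is $\E f(xg)f'(xg^{-1})f''(x)$, where $f'(x)=f_{01}(xt)$ and $f''(x)=f_{00}(x)f_{11}(xt)$.

Restrict to a coset of $A^k$, write $x=(a,s)$, and take Fourier transforms in $a$. With coordinatewise operations, and with square roots taken in $\mu_p$, the average becomes
\[
\sum_{\xi\in\mathbb F_{p'}^k}\E_{s,\zeta}\ \hat f_\sigma(\xi\sigma^{-1/2})\ \hat f'_{\sigma'}(\xi\sigma'^{-1/2})\ \hat f''_s\bigl(-\xi s^{-1/2}(\zeta^{1/2}+\zeta^{-1/2})\bigr),\qquad\sigma=s\zeta,\quad\sigma'=s/\zeta .
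\]
Fix $\xi$ with support $S$, and fix $s$ and $\zeta$ outside $S$. Allowing $\zeta=1$ in the coordinates of $S$ costs a factor at most $2^{|S|}$ in the average of the absolute values, and makes $\sigma$ and $\sigma'$ independent there. Given $s$, the frequency in the third factor determines $\zeta$ up to $2^{|S|}$ choices, so this factor has mean square at most $(2/p)^{|S|}$. Applying Cauchy--Schwarz, first inside $S$ and then in the other variables and $\xi$, we bound the sum by
\[
\Bigl(\sum_\xi(8/p)^{|\operatorname{supp}\xi|}\,\E_\sigma|\hat f_\sigma(\xi)|^2\Bigr)^{1/2}
=\bigl\langle f,\ (\Pi+\tfrac8p(1-\Pi))^{\otimes k}f\bigr\rangle^{1/2},
\]
where $\Pi$ averages over $\mathbb F_{p'}$. By \eqref{eq:LS}, the average of $\Pi$ over the random action has norm at most $2p^{-1/3}$ on centred functions. This proves the case $m=2$.

For $m>2$, condition on $h_1,\dots,h_{m-2}$, and choose in each coordinate a random equivariant identification $W=\Z_p^{m-2}\times W'$. We may take $(h_{m-1},h_m)$ to be a random free pair on $W'$. Apply the case $m=2$ on the cosets of $\Alt(W')^k$. This gives the bound $(\E\ip{g,T'g})^{c}$, where $g(x)=\prod_{\omega\in\{0,1\}^{m-2}}f_{\omega00}(xh^\omega)$ and $T'$ is the noise operator of $\Alt(W')^k$.

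Now $T'$ is an average of projections onto the invariants of subgroups $\Alt(W')^S$. These projections increase if we replace each factor by a random free copy of $\Z_p$. So $\ip{g,T'g}\le\E g(x)g(xh')$, where each coordinate of $h'$ is independently trivial with probability $p^{-\Omega(1)}$, and otherwise completes $h_1,\dots,h_{m-2}$ to a uniformly random free $(m-1)$-tuple. Condition on $x$ and the $h_i$ in the coordinates where $h'$ is trivial, apply the induction hypothesis in the others, and use Jensen's inequality.
\end{proof}

\subsection{Absorbers}

An \emph{absorber} consists of a set $Y'$ of size at most $z$, a subset $Y^\circ$, and a finite set of indices called clamps. For each $j$ and each clamp $\lambda$ there is a set $\Sigma_{j,\lambda}\subseteq Y'$, and each of its points $y$ has an integer exponent $e_j(y)$. For fixed $j$ these sets are disjoint. We require that for each $y\in Y^\circ$ there are distinct clamps $\lambda_1,\dots,\lambda_d$ such that any two of the sets $\Sigma_{j,\lambda_j}$ intersect in exactly $\{y\}$, and that all $e_j(y)=1$.

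Let $\sqrt n\le N\le n$ and $V\supseteq Y'\times[N]$. Let $\kappa\colon V\to[n]$ be a random bijection whose law is invariant under $\Alt(N)$ acting on any one fibre $\{y\}\times[N]$. Norms and inner products refer to this law. Choose independent uniform $g_\lambda\in\Alt(N)$. The \emph{views} are $\kappa_j=\kappa\Theta_j$, where
\begin{equation}\label{eq:Theta}
\Theta_j(y,a)=(y,g_\lambda^{e_j(y)}a)\quad\text{for }y\in\Sigma_{j,\lambda},
\end{equation}
and $\Theta_j$ fixes all other points.

\begin{lem}\label{lem:CS}
There is $c=c(d)>0$ such that for all $j$, all $y\in Y^\circ$ and all real $f_i$ with $|f_i|\le1$,
\[
\Bigl|\E\prod_if_i(\kappa_i)\Bigr|\le\ip{f_j,A_yf_j}^c .
\]
Here $A_y$ acts on each isotypic component for the copy of $\Alt(N)$ on the fibre of $y$ as a nonnegative scalar. If the corresponding irreducible representation has dimension $\Delta$, this scalar is at most $\Delta^{-c}$ plus a tiny term.
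\end{lem}

\begin{proof}
By Linnik's theorem we can choose $p=N^{\Omega(1)}$ and $p'$ as above with $p^dp'\le\sqrt N$. Divide $[N]$ into \emph{cells} of size $p^dp'$ and a smaller remainder. Fix a free action of $\Z_p^{d-1}$ on each cell, with factors indexed by $l\ne j$. Let $P_l$ be the product of the $l$th factors over the cells.

Write $\kappa_x$ for the restriction of $\kappa$ to the fibre of $x$. Let $h\in P_l$ act on our probability space by replacing $g=g_{\lambda_l}$ with $hg$, and $\kappa_x$ with $\kappa_xg^{e_l(x)}(hg)^{-e_l(x)}$ for $x\in\Sigma_{l,\lambda_l}$. This preserves the measure and the $l$th view. The actions for different $l$ commute, since the only coordinate they share is $\kappa_y$, which $h$ replaces with $\kappa_yh^{-1}$. So $d-1$ applications of Cauchy--Schwarz give
\[
\Bigl|\E\prod_if_i(\kappa_i)\Bigr|^{2^{d-1}}\le\E\prod_{\omega\in\{0,1\}^{d-1}}f_j(\kappa_j^\omega),
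\]
where $\kappa^\omega_j$ is the $j$th view after applying $h^\omega$, and the $h_l\in P_l$ are uniform.

Put $g=g_{\lambda_j}$, and take the restrictions of the $j$th view to the fibres over $\Sigma_{j,\lambda_j}$ as variables in place of those of $\kappa$. They are independent of $g$. In these variables $g$ affects $\kappa_j^\omega$ only on the fibre of $y$, where $\kappa_j^\omega$ equals $\kappa_j$ multiplied on the right by $g^{-1}(h^\omega)^{-1}g$.

Call a cell \emph{good} if all $h_l$ are nontrivial on it. Write $g=g'g''$, with $g'$ uniform in the product of the alternating groups of the good cells and $g''$ uniform in $\Alt(N)$. Condition on $h$, $g''$ and everything off the fibre of $y$, and apply Lemma \ref{lem:cube} and Jensen's inequality. This gives the required bound, where $A_y$ is the average over $h$ and $g''$ of the $g''$-conjugate of the noise operator on the good cells.

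Thus $A_y$ is positive semidefinite, and it averages over a conjugation-invariant random permutation. The cells are independent, and in each of them the expected proportion of fixed points is $p^{-\Omega(1)}$. So this permutation has $N^{1-\Omega(1)}$ fixed points except with tiny probability, and \eqref{eq:LS} bounds the eigenvalues.
\end{proof}

For $S\subseteq Y^\circ\times[N]$, let $H_S$ be the product of the alternating groups on the intersections of $S$ with the fibres. Put $H=H_{Y^\circ\times[N]}$.

\begin{prop}\label{prop:abs}
There is $c_0=c_0(d)>0$ with the following property. Let $T=\E_S\Pi_{H_S}$, where $S$ is a random set containing each point with probability at most $1/(|Y'|L^4)$. Suppose that $0\le f_j\le n^2$, and that each $Tf_j$ is within tiny $L^1$ distance of a function bounded by $n^{c_0}$. Then
\[
\E\prod_jf_j(\kappa_j)=\E\prod_j(\Pi_Hf_j)(\kappa_j)+o(1).
\]
\end{prop}

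\begin{proof}
Let $k=L/\sqrt{\log L}$, so that $2^k=n^{o(1)}$ while $L^{-k/3}$ is tiny. Fix $j$, take any functions $f_i$ bounded by $n^3$ for $i\ne j$, and put $\varphi=\E[\prod_{i\ne j}f_i(\kappa_i)\mid\kappa_j]$. We claim that $\|(1-T)^k\varphi\|_2$ is tiny.

For $y\in Y^\circ$, let $U_y$ apply $N/L$ steps of the lazy random $3$-cycle walk on the fibre of $y$. By \eqref{eq:3cyc}, the nonnegative operator $(1-U_y)^k$ is tiny on levels at most $\sqrt L$, and at least $1/2$ on levels at least $L^2$. On levels above $\sqrt L$ the operator $A_y$ is tiny. So Lemma \ref{lem:CS}, applied with $(1-U_y)^k\varphi$ in the $j$th place, shows that $\ip{\varphi,(1-U_y)^k\varphi}$ is tiny.

Hence, up to a tiny error, $\varphi$ has level less than $L^2$ on every fibre over $Y^\circ$. The corresponding representations of $H$ occur in a permutation representation on tuples of at most $|Y'|L^2$ points. Each tuple meets $S$ with probability at most $L^{-2}$, so $0\le1-T\le L^{-2}$ in these representations. The claim follows.

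By the claim, we can replace each $f_j$ in turn by $f_j-(1-T)^kf_j$ at tiny cost, and this does not change $\Pi_Hf_j$. The new function is a combination of $Tf_j,\dots,T^kf_j$ whose coefficients have total size at most $2^k$. At a further tiny cost we may therefore assume that it is bounded by $n^{2c_0}$. Now average each function over each fibre over $Y^\circ$, one at a time. By Lemma \ref{lem:CS}, each of these at most $dz$ steps costs $O(n^{2dc_0}N^{-c^2})$. The total is $o(1)$ if $c_0$ is small.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first choose a scale at which the target sets have no strong local structure. We then lay out the cycles of each word, pack, and absorb.

Let $B_1,\dots,B_d$ have density at least $\alpha=n^{-1/M}L^C$. Only a tiny proportion of permutations have more than $L^2$ cycles. So there is an even permutation $\pi_j$ of an $n$-set $V_j$, with at most $L^2$ cycles, in whose conjugacy class $B_j$ has density at least $\alpha/2$. We call elements of $V_j$ \emph{positions} and elements of $[n]$ \emph{labels}.

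Let $\Omega_j$ be a parity class of bijections $\kappa\colon V_j\to[n]$ in which the set $\{\kappa:\kappa\pi_j\kappa^{-1}\in B_j\}$ has density at least $\alpha/2$. Let $\nu_j$ be the uniform measure on this set, and $F_j\le2/\alpha$ its density on $\Omega_j$. Information in direction $j$ refers to $F_j$, and is at most $L$.

\subsection{Parameters}

\subsubsection*{The absorber}
Let $Q'$ be given by Lemma \ref{lem:box} with $D=L^{10}$. Prolong each track with a station in $Q'$ by a tail of large constant length at both ends, and put a clamp on it with one gate in each tail. Then hang trees of depth $\max_j|s_j|$ on all stubs. Call the result $Y'$. Both $b(Y')$ and $|Y'\setminus Q'|$ are $O(L^{-5}|Q'|)$. Let $Y^\circ$ be the set of $y\in Q'$ for which every $s_j^{-1}y$ is defined in $Q'$.

Suppose that an action $\phi$ contains $Y'\times[N']$, and that $\phi_g$ is obtained by twisting each clamp $\lambda$ by $g_\lambda$. As in Section \ref{sec:surg}, $\phi_g(w_j)$ is the conjugate of $\phi(w_j)$ by a permutation $\vartheta_j$ that moves only stations between gates. Therefore
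\begin{equation}\label{eq:conj}
\phi_g(u_j)=\Theta_j\phi(u_j)\Theta_j^{-1},\qquad\Theta_j=\phi_g(s_j)\vartheta_j\phi(s_j)^{-1}.
\end{equation}
The gates of each clamp are far from the tracks of all other clamps, so $\Theta_j$ has the form \eqref{eq:Theta}.

For $y\in Y^\circ$, let $\lambda_j$ be the clamp on the $j$-track with station $s_j^{-1}y$. Away from the gates and wires of this clamp, $\Sigma_{j,\lambda_j}$ consists of points $u_j^ay$ with $|a|\le D$. By Lemma \ref{lem:box}, any two of these sets meet only in $y$. So $Y'$ is an absorber.

\subsubsection*{The scales}
Put
\[
\gamma=\min\bigl(c_0/2,\,1/(1000d)\bigr),\qquad k_0=\lceil4d/\gamma^2\rceil,\qquad\delta=1/(|Y'|L^8),\qquad\upsilon=(\delta/16)^{k_0}L^{-4}.
\]
Let $Q$ be given by Lemma \ref{lem:box} with $D=L^{10}/\upsilon^2$, so that $b(Q)=O(\upsilon L^{-5}|Q|)$. For $0\le i\le k_0$ put
\[
r_i=4^{-i}|Q|L^5/\upsilon,\qquad p_i=(\delta/4)^iL^{-4}/r_0 .
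\]
Let $z$ be a fixed power of $L$ exceeding $(L^{10}/p_{k_0})^2$, and let $\Lambda=z^2/\alpha$. None of the parameters before $\Lambda$ depends on $C$, so \eqref{eq:Lambda} holds when $C$ is large.

Call a cycle of $\pi_j$ \emph{short} if its length is less than $L^5/p_{k_0}$. Let $\sigma_j$ denote the restriction of $\kappa\in\Omega_j$ to the short cycles. Make each position on the other cycles a \emph{centre} independently with probability $p$. Let $\Phi_j(p,r)$ be the information in the labels of all positions that are not within distance $r$ of a centre along their cycle. This can only increase when $p$ or $r$ decreases.

For some $i<k_0$, the sum $\sum_j\Phi_j$ increases by at most $\gamma^2L/4$ between $(p_i,r_i)$ and $(p_{i+1},r_{i+1})$. Starting from $(p_i,r_i)$, multiply both parameters by $1-L^{-2}$ a total of $L^2$ times. One of these steps increases the sum by $O(1/L)$. So there are $(p^+,r^+)$ and $(p,r)=(1-L^{-2})(p^+,r^+)$ such that, for every $j$,
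\begin{equation}\label{eq:scale}
\Phi_j(p,r)-\Phi_j(p^+,r^+)=o(1),\qquad\Phi_j(\delta p,r)-\Phi_j(p^+,r^+)\le\gamma^2L/4 .
\end{equation}
Note that $\upsilon\le pr\le L^{-4}$ and $r\ge|Q|L^5$.

\subsubsection*{The line system}
Let $K_1$ be a large constant. In $\widehat Q$, prolong each $j$-track with a station in $Q$ by $K_1$ stations at both ends. The image of its stations under $s_j$ is a \emph{main} $j$-line. Let $Y$ be the union of the main lines in all directions, and let the $j$-lines be the nonempty intersections of $Y$ with the orbits of $u_j$.

Tracks separate within $K_0$ steps of leaving $Q$, so main lines are indeed lines. The other lines, which we call \emph{minor}, have bounded diameter, and there are $O(b(Q))$ of them. By Lemma \ref{lem:box}, any bigon or triangle formed by lines comes from a relation in $\FF$. Independence and the definition of $M$ now show that $Y$ is a line system.

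A \emph{slot} for a $j$-line is a copy of it in $V_j$, with powers of $u_j$ replaced by the same powers of $\pi_j$.

\subsection{The layout}

For each $j$, choose centres with probability $p$. The \emph{holes} are the maximal intervals of positions within distance $r^+$ of a centre. Except with tiny probability the following hold, and we assume that they do:
\begin{itemize}
\item every cycle that is not short has a centre in each interval of length $L^2/p$;
\item each hole contains at most $L^2$ centres;
\item there are $(1+o(1))pn$ holes, and their total size is within $n^{2/3}$ of a deterministic number that does not depend on $j$.
\end{itemize}
The $r^+-r$ positions at each end of a hole form a \emph{collar}. We divide each collar into an outer, a middle and an inner third.

\emph{Outer tiling.} An outer period is an interval made up of one slot for each main $j$-line, in a fixed order. Its length is $P_j=(1+O(\upsilon L^{-5}))|Q|$. Cover each interval between consecutive holes by consecutive outer periods, with an independent uniform phase, ending in the outer thirds of the two adjacent collars.

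\emph{Inner tiling.} An inner period has one interval for the stations of each $j$-track of $Y'$, each followed by $K$ unused positions. Its length is $P_j'=(1+O(L^{-5}))|Y^\circ|$. In each hole, enlarge the part between the collars by fewer than $P_j'$ positions to get an \emph{inner window} whose length is divisible by $P'_j$. Cover it by consecutive inner periods, with an independent uniform phase, ending in the inner thirds.

The collars have total length $\Theta(prnL^{-2})$, and each is longer than a period by a factor $\Omega(L^3)$. So by moving the ends of the tilings within their thirds, we can arrange that the total numbers $N$ of outer periods and $N'$ of inner periods are deterministic and do not depend on $j$. We identify $(y,a)\in Y^\circ\times[N']$ with the position of $s_j^{-1}y$ in the $a$th inner period. In this way the groups $H$ and $H_S$ act on $\Omega_j$.

\emph{Middle thirds.} Here we put $N$ slots for each minor $j$-line. For each $i\ne j$ we also put $n/z$ \emph{spare tuples}, each consisting of as many isolated positions as there are positions on short cycles of $\pi_i$. We keep all of these a large constant distance apart. They use an $o(1)$ proportion of the middle thirds.

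\subsection{Information in the layout}

Each $y\in Y$ now has $N$ positions in $V_j$, one in each slot of its $j$-line. Put $m=N(p^+-p)/4$, and let $t$ be uniform in $(N-2m,N-m]$. For $\kappa\in\Omega_j$ we consider the following data, each of which determines the one before it.
\begin{itemize}
\item $\mathcal P_j$ consists of $\sigma_j$ and, for each $y\in Y$, the set $X_y$ of labels on the positions of $y$.
\item $\mathcal S_j$ consists of $\mathcal P_j$ and the labels in $t$ uniformly random slots of each $j$-line.
\item The coset $\kappa H$.
\item The coset $\kappa H_S$. Here we retain each centre with probability $\delta$, and $S$ is the part of $Y^\circ\times[N']$ that lies in inner windows with a retained centre.
\end{itemize}

\begin{lem}\label{lem:layout}
We have $I(\mathcal P_j)-I(\sigma_j)=o(1)$, $\ I(\kappa H)-I(\mathcal S_j)=o(1)$ and $I(\kappa H_S)-I(\kappa H)\le\gamma^2L/2$.
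\end{lem}

\begin{proof}
In each interval between holes, take a longest window whose length is divisible by $P_j$. A given position not on a short cycle lies outside these windows with probability $O(L^{-4})$. By Lemma \ref{lem:BL}(1), applied conditionally on $\sigma_j$, revealing all labels outside the windows adds $o(1)$ to the information. By Lemma \ref{lem:phase}, so does then revealing the set of labels in each class. These data determine $\mathcal P_j$, which proves the first statement.

The data $\mathcal S_j$ include all labels outside the holes and the unused main slots. Except with tiny probability, we can couple the unused slots to lie in a family that contains each slot independently with probability $p^+-p$. They are then within distance $r^+$ of new centres added at this rate. Hence $I(\mathcal S_j)\ge\Phi_j(p^+,r^+)-o(1)$.

The labels outside the inner windows carry information at most $\Phi_j(p,r)+o(1)$. By Lemma \ref{lem:phase}, we add $o(1)$ by also revealing $\kappa$ up to even permutations of each of the $P_j'$ classes in the inner windows. Given this, the orderings of the classes are independent under the uniform measure. To determine $\kappa H$ it remains to reveal the orderings of the classes that do not correspond to $Y^\circ$.

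Adding a constant to all the phases preserves the partition into classes. So, given that partition, each class is of this kind with probability $O(L^{-5})$. By Shearer's inequality, revealing these orderings adds $O(L^{-4})$. Thus $I(\kappa H)\le\Phi_j(p,r)+o(1)$. The same argument for the windows with a retained centre gives $I(\kappa H_S)\le\Phi_j(\delta p,r)+o(1)$. Now apply \eqref{eq:scale}.
\end{proof}

Put $\hat F_j=F_j/\Pi_HF_j$. Call $\kappa$ \emph{rough} if $\Pi_{H_S}\hat F_j(\kappa)>n^\gamma$ with probability more than $1/2$ over $S$. Call a coset of $H$ \emph{good} if $\Pi_HF_j\ge1/n$ on it and its rough elements carry at most half of its $\nu_j$-mass.

By the last part of Lemma \ref{lem:layout}, the expectation of $\log^+\Pi_{H_S}\hat F_j$ under $\nu_j$ is at most $\gamma^2L$. Three applications of Markov's inequality give, on average over the layout,
\begin{equation}\label{eq:good}
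\nu_j(\kappa H\text{ is not good})\le4\gamma+o(1).
\end{equation}

Let $f_j$ equal $\hat F_j$ on the non-rough elements of good cosets, and zero elsewhere. Then $f_j\le n^2$, and $\Pi_Hf_j\ge1/2$ on good cosets.

We check that these functions satisfy the hypothesis of Proposition \ref{prop:abs}, taking as the random set the union $S^*$ of $L^2$ independent copies $S_a$ of $S$. Each point lies in $S^*$ with probability at most $L^4\delta$, as required. Split $f_j$ according to the first $a$ for which $\Pi_{H_{S_a}}\hat F_j\le n^\gamma$. After applying $\Pi_{H_{S^*}}$, each piece is at most $n^\gamma$. The part where there is no such $a$ has expected $L^1$ norm at most $2^{-L^2}$ on every coset. So $Tf_j\le L^2n^\gamma\le n^{c_0}$, up to a tiny error in $L^1$.

\subsection{Choosing the labels}

Suppose that we are given layouts, labellings $\sigma_1,\dots,\sigma_d$ of the short cycles, and $N$-sets $X_y$ for $y\in Y$, with no label used twice. Let the values of the private point of a line be its slots. A packing of length $t$ then fills $t$ slots of every line. Its \emph{random completion} in direction $j$ is the element of $\Omega_j$ obtained as follows.
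\begin{enumerate}
\item Use $\sigma_j$ on the short cycles, and the packing on the filled slots.
\item Put the unused labels of each $X_y$ on the remaining positions of $y$, in a uniformly random order.
\item For each $i\ne j$, put the labels of $\sigma_i$ on a uniformly random one of the spare tuples for $i$.
\item Assign the other labels uniformly at random, subject to the parity condition.
\end{enumerate}
Let $\Psi_{j,t}$ be the probability that the $H$-coset of the random completion is not good. This is a $j$-symmetric function of the packing.

\begin{lem}\label{lem:labels}
The data above can be chosen so that some packing has $\sum_j\Psi_{j,t}\le1/2$.
\end{lem}

\begin{proof}
Choose the layouts at random, and sample the $\sigma_i$ independently from the $\nu_i$. Each $\sigma_i$ has density at most $2/\alpha$, so it uses any given label with probability at most $\Lambda/n$. Thus the $\sigma_i$ use disjoint sets of labels with probability $1-o(1)$. Choose the $X_y$ uniformly from the remaining labels.

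Fix $j$ and $\sigma_j$. Take a uniformly random bijection extending $\sigma_j$, and swap the labels of $\sigma_i$ into a random spare tuple. Averaged over the $\sigma_i$ that avoid $\sigma_j$, the result has a density that is the mean of $n/z$ densities. Each of these is at most $\Lambda$ and depends only on its own tuple. By the dual of the variance form of Lemma \ref{lem:BL}(1), their mean has variance $O(\Lambda z/n)=o(1)$.

Applying this to each $i\ne j$ in turn, we see that omitting step (3), and choosing the $X_y$ without regard to the $\sigma_i$ with $i\ne j$, changes the joint law of $\mathcal P_j$ and the labels outside the slots by $o(1)$. The parity can be corrected afterwards by exchanging the labels of two fixed unused positions.

By Lemma \ref{lem:layout} and Pinsker's inequality, we may next give $\mathcal P_j$ its law under $\nu_j$, at a cost of $o(1)$. Suppose that the filled slots are sampled from $\nu_j$ conditioned on $\mathcal P_j$. Then $\mathcal S_j$ has its law under $\nu_j$, and the completion is uniform given $\mathcal S_j$. By Lemma \ref{lem:layout} again, the law of its $H$-coset is within $o(1)$ of the law under $\nu_j$. So by \eqref{eq:good} the mean of $\Psi_{j,t}$ in this experiment is at most $4\gamma+o(1)$.

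Also $\E[F_j\mid\mathcal P_j]\ge1/L$ with probability $1-o(1)$, as this is so under $\nu_j$. In that case, $\nu_j$ conditioned on $\mathcal P_j$ induces a $j$-symmetric density at most $\Lambda/z$ on full packings. Fix data for which this holds for every $j$, and for which the means of the $\Psi_{j,t}$ sum to at most $4d\gamma+o(1)$. Now apply Proposition \ref{prop:pack}.
\end{proof}

\subsection{Assembling the solution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the packing given by Lemma \ref{lem:labels}, and extend it to a full packing uniformly at random. We build a partial action $G$ as follows.

Take one copy of $Q$ for each box. Whenever two main $j$-lines occupy adjacent slots, wire the corresponding tracks together with $2K_1$ intermediate stations. At the ends of the outer tilings leave tails with $K_1$ stations. For each short cycle of $\pi_j$ add a closed $j$-track with the same number of stations. Hang trees of large constant depth on all stubs, and finally add $Y'\times[N']$.

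Each box gives a copy of $Y$ in $G$, and these copies are disjoint. We call the images under $s_j$ of the stations of the closed $j$-tracks the \emph{short points} of direction $j$. The only tracks of $G$ outside $Y'\times[N']$ that can have unbounded length are the chains of main tracks and the closed tracks.

Since $\ip{u_i}\cap\ip{u_j}$ is trivial for $i\ne j$, an orbit of $u_j$ passing a wire or a closed track of another direction picks up at most one of its points. So the stations $s_j^{-1}y$ of each minor $j$-line in each box lie on a track of their own. The same is true of $s_j^{-1}y$ for each short point $y$ of direction $i\ne j$.

We can therefore define $\iota_j\colon G\to V_j$ track by track:
\begin{itemize}
\item for a point $y$ of a box, send $s_j^{-1}y$ to the position of $y$ in the slot used by that box;
\item send the closed $j$-tracks to the short cycles;
\item for each $i\ne j$, send the stations $s_j^{-1}y$ of the short points $y$ of direction $i$ to a random spare tuple for $i$;
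\item send $Y'\times\{a\}$ to the $a$th inner period;
\item put the remaining $O(\upsilon L^{-5}n)$ bounded tracks in the middle thirds, well apart.
\end{itemize}
We have $b(G)=O(prnL^{-5})$, while $\Omega(prnL^{-2})$ positions are unused. So Lemma \ref{lem:complete} gives an action $\phi$ on an $n$-set $V$ and bijections $\iota_j\colon V\to V_j$.

Define a random bijection $\kappa\colon V\to[n]$ by labelling the points of the boxes according to the packing, the short points according to the $\sigma_j$, and all other vertices uniformly at random, subject to $\kappa$ having a fixed parity. We prescribe the parities of the $\iota_j$ so that $\kappa\phi(s_j)\iota_j^{-1}\in\Omega_j$. Twist the clamps of $Y'$ by independent uniform elements of $\Alt(N')$, and put
\[
\kappa_j^*=\kappa\Theta_j\phi(s_j)\iota_j^{-1}\in\Omega_j .
\]
For each $j$, this has the law of the random completion in direction $j$. So with probability at least $1/2$ all the cosets $\kappa_j^*H$ are good. Applying Proposition \ref{prop:abs} conditionally on the full packing, $\phi$ and the $\iota_j$, we obtain
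\[
\E\prod_jf_j(\kappa_j^*)=\E\prod_j(\Pi_Hf_j)(\kappa^*_j)+o(1)\ge2^{-d-1}-o(1)>0 .
\]
Hence in some outcome $F_j(\kappa_j^*)>0$ for every $j$. By \eqref{eq:conj},
\[
\kappa\,\phi_g(u_j)\,\kappa^{-1}=\kappa_j^*\,\pi_j\,(\kappa_j^*)^{-1}\in B_j\qquad\text{for every }j .
\]
Since $\phi_g$ acts by even permutations, the sets $B_j$ contain the pattern.
\end{proof}

\section{Concluding remarks}

We have not tried to optimise the power of the logarithm. For a single product-free set it can be removed altogether \cite{KLM}, and it would be interesting to know whether the sets of Section \ref{sec:obs} are extremal, or extremal up to a constant factor, for longer Brauer configurations.

Our results leave the exponent open only when $M=1$ and no word lies in the group generated by the others. The threshold can then be much smaller than $1/n$; for a basis of $\FF$ it is zero.

\begin{problem}
Determine $\tau_n(u)$ for the remaining independent patterns.
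\end{problem}

The question in \cite{KLM} concerns all equations $w=1$, including those that cannot be solved for any variable. Sections \ref{sec:pack} and \ref{sec:abs} do not refer to the free group, but the surgery in Section \ref{sec:surg} depends on it.

\begin{problem}
For which one-relator groups does Theorem \ref{thm:main} remain true with that group in place of $\FF$?
\end{problem}

\end{document}
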